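\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\sh}{\mathop{\rm sh}\nolimits}
\newcommand{\CP}{\mathbb{C}{\rm P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{On equivariant genera and the Petrie conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1972 Petrie conjectured that a homotopy complex projective space with a nontrivial smooth circle action has the standard Pontryagin classes. For a torus acting on a manifold of dimension $2n$, this conclusion was known when the rank of the torus exceeds $(n+1)/4$.

We prove it for tori of rank two, in every dimension and with no assumption on the fixed point set. We also show that each equivariant Hirzebruch genus of such an action is that of a linear action, up to an explicit factor. For even $n$ this factor is 1.
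\end{abstract}

\section{Introduction}

Let $h$ be a Hirzebruch genus of oriented manifolds, given by an even power series $H$. If a torus $T$ acts smoothly on a closed oriented manifold $X$, then the equivariant genus $h^T(X)$ is a power series on the Lie algebra of $T$ with constant term $h(X)$. The genus is {\it rigid} on $X$ if this series is constant.

Atiyah and Hirzebruch \cite{AH} proved that the $L$-genus is always rigid, and that the equivariant $\hat A$-genus of a nontrivial action on a connected spin manifold is zero. Krichever \cite{Kr} established rigidity for the two-parameter Todd genus. Musin \cite{Mus2} proved the converse: a genus which is rigid on all manifolds is a generalized Todd genus. His proof uses only linear actions on complex projective spaces.

One may also reverse the question and ask what these properties of genera say about the manifold. The classical test case is again the projective space. We call a closed smooth manifold $X$ a {\it cohomology} $\CP^n$ if $H^*(X;\Z)=\Z[x]/(x^{n+1})$ with $\deg x=2$. For each $n\ge3$ there are infinitely many manifolds homotopy equivalent to $\CP^n$ with different Pontryagin classes. Petrie \cite{Pe1} conjectured that if such a manifold has a nontrivial smooth circle action, then
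$$
p(X)=(1+x^2)^{n+1}. \eqno (1.1)
$$
In particular, every genus should take the same value on $X$ as on $\CP^n$. He also constructed circle actions whose weights are not those of any linear action.

The conjecture is known for $n\le4$ (Dejter \cite{Dej}, James \cite{Ja}; see also Musin \cite{Mus1}). It is also known for actions with at most four fixed components (Wang \cite{Wa}, Tsukada and Washiyama \cite{TW}, Masuda \cite{Ma}). Hattori \cite{Ha} proved it when the action preserves a stably complex structure with $c_1=(n+1)x$. Dessai \cite{De} used elliptic genera to treat certain ${\rm Pin}(2)$-actions with $n<12$.

For larger tori, Petrie \cite{Pe2} obtained (1.1) when the rank is $n$. Dessai and Wilking \cite{DW} reduced this to rank greater than $(n+1)/4$, which is the best published bound known to us.

In this paper we show that {\it (1.1) holds for every cohomology $\CP^n$ with an effective smooth action of a two-dimensional torus}, and we compute all equivariant genera of such an action (Section 5). The case of the circle itself remains open.

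The indices of twisted Dirac operators on $X$ combine into one Laurent polynomial in three variables. We determine enough of its Newton polytope (Section 3) to apply Euler's formula, which excludes all exotic faces (Section 4). The use of these indices and of their degrees is due to Petrie and Hattori, and the expansions in Section 3 are of the kind introduced in \cite{GLS}. Section 4 is modelled on Melchior's proof \cite{Me} of the Sylvester--Gallai theorem. That theorem has been applied to weights of torus actions in other ways, see \cite{Sk,Ni}.

\section{Weights of actions on cohomology projective spaces}

\subsection{The linear model}

Let a torus $T$ act smoothly on a cohomology $\CP^n$, denoted by $X$ and oriented by $x^n$. We identify $H^2(BT;\Z)$ with the weight lattice and lift $x$ to $H^2_T(X;\Z)$. We need the following standard facts (see \cite[Ch. VII]{Br} and \cite{Pe1}).

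The components $F_a$ of $X^T$ are indexed by a finite set $A$ of distinct weights, so that $x|_{F_a}=a+y$ and $H^*(F_a;\Z)=\Z[y]/(y^{m_a})$. We have $\sum m_a=n+1$ and
$$
H^*_T(X;\Z)=H^*(BT;\Z)[x]\Big/\prod_{a\in A}(x-a)^{m_a}.
$$
The restriction of this ring to $X^T$ is injective. The linear action on $\CP^n$ with the same $a$ and $m_a$ is called the {\it linear model} of $X$.

\begin{lemma}
Let $Z\subset X$ be a closed connected oriented invariant submanifold of dimension $2l$. Suppose that it contains $F_b$ for $b$ in a nonempty set $B$ and misses the other fixed components. Then there is a homogeneous polynomial $Q_Z$ of degree $\sum_{b\in B}m_b-1-l$ in $x$ and the weights such that on each $F_a\subset Z$
$$
Q_Z\cdot e(F_a,Z)=\pm\prod_{b\in B\setminus\{a\}}(x-b)^{m_b}.
$$
Here $e(F_a,Z)$ is the equivariant Euler class of the normal bundle of $F_a$ in $Z$. Moreover, $Q_X=\pm1$.
\end{lemma}

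\begin{proof}
The equivariant class dual to $Z$ is a polynomial of degree $n-l$ which vanishes on $F_b$ for $b\notin B$. Hence it equals $Q_Z\prod_{b\notin B}(x-b)^{m_b}$. For $Z=F_a$ the factor $Q_Z$ is a constant, and it is $\pm1$ because $\int_{F_a}y^{m_a-1}=\pm1$. This gives the formula for $e(F_a,X)$. Now divide by the Euler class of the normal bundle of $Z$.
\end{proof}

Choose an invariant complex structure on the normal bundle of $F_a$. Let $w_i+y_i$ be its equivariant Chern roots. The $w_i$ are the {\it weights at} $a$; they are defined up to sign. By Lemma 2.1,
$$
\prod_i(w_i+y_i)=\pm\prod_{b\ne a}(x-b)^{m_b},\qquad
\prod_i w_i=\pm\prod_{b\ne a}(a-b)^{m_b}. \eqno (2.1)
$$

Put $\sh z=e^{z/2}-e^{-z/2}$. Let $\hat A^T(X)$ be the total equivariant $\hat A$-class. Its quotient by the corresponding class of the linear model is
$$
\mathcal B(X)=\hat A^T(X)\prod_{b\in A}\left(\frac{\sh(x-b)}{x-b}\right)^{m_b}.
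$$
This class is even, i.e. it has only components of degree divisible by 4. From (2.1) we get
$$
\mathcal B(X)|_{F_a}=\pm\,\beta_a(y)\,
\frac{\prod_{b\ne a}\sh(x-b)^{m_b}}{\prod_i\sh(w_i+y_i)},
\qquad
\beta_a(y)=\hat A(F_a)\left(\frac{\sh y}{y}\right)^{m_a}. \eqno (2.2)
$$
We denote by $\psi_a$ the value of (2.2) at $y=0$. These are the functions introduced by Petrie \cite{Pe1}.

\subsection{Circle actions}

In the rest of Section 2, $T$ is a circle acting nontrivially. Then $A\subset\Z$, and we take all weights positive. Let $D=\max A-\min A$. For integers $w,d\ge1$ put
$$
\nu_a(w)=\sum_{|b-a|=w}m_b-\#\{i: w_i=w\},\quad
\mu_a(d)=\sum_{d|w}\nu_a(w),\quad
\delta_a=\sum_w w\,\nu_a(w).
$$
Thus $\nu_a=0$ means that the weights at $a$ are those of the linear model. If $\nu_a(w)>0$, then $a+w$ or $a-w$ lies in $A$. By (2.1),
$$
\sum_w\nu_a(w)=0,\qquad \sum_w\nu_a(w)\log w=0. \eqno (2.3)
$$

\begin{lemma}
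{\rm (i)} $\mu_a(d)\ge0$, with equality if $d$ is a prime power. In particular, every weight at $a$ divides some $a-b\neq0$.

{\rm (ii)} If $\nu_a\ne0$, then $\nu_a(w)>0$ for some $w<D/4$.
\end{lemma}

\begin{proof}
(i) The fixed set of a cyclic 2-subgroup of $T$ has Euler characteristic $n+1$. By Smith theory its total mod 2 Betti number is at most $n+1$. So it has no odd mod 2 cohomology and is orientable. The fixed set of a cyclic group of odd order in an orientable manifold is again orientable.

Therefore Lemma 2.1 applies to the component $Z$ of $X^{\Z/d}$ through $F_a$. Every $b\in B$ is congruent to $a$ modulo $d$, so $\mu_a(d)\ge\deg Q_Z\ge0$. For a prime $p$, (2.1) gives $\sum_{j\ge1}\mu_a(p^j)=0$, and so each term vanishes.

(ii) Let $w_0\le D$ be the largest element of the support of $\nu_a$. Then $\mu_a(w_0)=\nu_a(w_0)>0$. For $w\le w_0$ put $g(w)=\max(0,\log(4w/w_0))$ and write $g(w)=\sum_{d|w}c(d)$. By M\"obius inversion,
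$$
c(w)=g(w)-g(w/2)-g(w/3),
$$
where terms with non-integer arguments are omitted. Since $\log2>\log(4/3)$, we have $c\ge0$ and $c(w_0)>0$. Hence $\sum\nu_a g=\sum\mu_a c>0$. Subtracting $\sum\nu_a(w)\log(4w/w_0)=0$, we obtain
$$
\sum_{w<w_0/4}\nu_a(w)\log\frac{w_0}{4w}>0.
$$
\end{proof}

In particular, $\nu_a=0$ if $|A|=2$. If $\nu_a\ne0$ at both end points of $A$, then $|A|\ge4$.

\subsection{Four fixed components}

Actions with four fixed components were studied by Masuda \cite{Ma}. We need only an estimate for their weights, and we prove it directly.

\begin{defn}
A positive integer $q$ is private for a pair $\{a,b\}\subset A$ if $A\cap(a+q\Z)=\{a,b\}$.
\end{defn}

\begin{lemma}
Let $q$ be private for $\{a,b\}$, let $\mu_a(q)=0$, and put $d=|a-b|$.

{\rm (i)} If $m_a\ne m_b$, then the weights private for $\{a,b\}$ are $m_b$ copies of $d$ at $a$ and $m_a$ copies of $d$ at $b$.

{\rm (ii)} If $m_a=m_b$, then the weights private for $\{a,b\}$ are the same at $a$ and at $b$. At most one of the weights at $a$ divisible by $q$ is $\le d/3$.
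\end{lemma}

\begin{proof}
Suppose that a private number $d'$ divides a weight at $a$ or at $b$. By Lemma 2.1 the corresponding component of $X^{\Z/d'}$ cannot contain only one fixed component. So it contains both $F_a$ and $F_b$, and $\mu_a(d')=\mu_b(d')$. Hence the hypothesis is symmetric in $a$ and $b$. The first assertion of (ii) also follows, by M\"obius inversion.

Let $Y$ be the component of $X^{\Z/q}$ through $F_a$ and $F_b$. Its weights at $a$ are $d/k_i$, $1\le i\le m_b$, where the $k_i$ are integers. The total Chern class of each weight subbundle over $F_a$ is an integer polynomial in $y$ of degree less than $m_a$. Factor these polynomials, set the generator of $H^2(BT)$ equal to 1, and put $z=y/(b-a)$. Since $Q_Y$ is constant, Lemma 2.1 gives
$$
E(z):=\prod_{i=1}^{m_b}(1+\gamma_ik_iz)\equiv(1-z)^{m_b}\pmod{z^{m_a}}.
$$
Here $E\in\Z[z]$ and the $\gamma_i$ are algebraic integers.

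If $m_a>m_b$, the congruence is an equality. Then $\gamma_ik_i=-1$ and all $k_i=1$. So $\mu_a(d)=\mu_b(d)=0$, and (i) follows from Lemma 2.2(i).

Let $m_a=m_b=m$. Then $E=(1-z)^m-cz^m$ with $c\in\Z$. If all $k_i$ equal $k$, the coefficient of $z^{m-1}$ shows that $k^{m-1}$ divides $m$. So $k\le2$ or $m=1$, as required.

Otherwise let $w$ be the largest weight of $Y$ at $a$, and let $Z$ be the component of $X^{\Z/w}$ through $F_a$ and $F_b$. Then $0<\deg Q_Z<m$. On $F_a$ the polynomial $Q_Z$ is proportional to the product of the Euler classes of the other weight subbundles of $Y$. Both have degree less than $m$, so they are proportional as polynomials. Thus $Q_Z$ divides the form $(b-x)^m-c(x-a)^m$. By symmetry it divides $(x-a)^m-c'(b-x)^m$ with $c'\in\Z$. Hence $cc'=1$ and $c=\pm1$.

The numbers $-\gamma_ik_i$ are therefore $1+\zeta$, where $\zeta$ runs through the distinct roots of $\zeta^m=c$. If $k_i\ge3$, all conjugates of $\gamma_i$ have modulus less than 1, so $\gamma_i=0$. This happens for at most one $i$.
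\end{proof}

\begin{prop}
Let $A=\{a_1<a_2<a_3<a_4\}$, and let $\nu_a\ne0$ for all $a\in A$. Then $\delta_{a_1}<D$ and $\delta_{a_4}<D$.
\end{prop}

\begin{proof}
By Lemma 2.2(i), the greatest common divisor of the differences $a-b$ divides all weights. Passing to a quotient circle, we may assume that it is 1. By Lemma 2.2(ii), the pairs $\{a_1,a_2\}$ and $\{a_3,a_4\}$ have length less than $D/4$. We call them {\it short}, and denote by $a'$ the partner of $a$ in its short pair. The other four pairs are {\it long}. The length of a long pair exceeds $D/2$ and is private for it. We make two observations.

\medskip
\noindent (a) {\it If $|a-b|$ is private for $\{a,b\}$, then $\mu_a(q)=0$ for some $q$ private for $\{a,b\}$.}

Let $c_1,c_2$ be the remaining points. Choose prime powers $q_j$ which divide $a-b$ but not $a-c_j$. If one of them is private, take it. Otherwise $q_j$ divides all but $m_{c_j}$ of the weights at $a$. Then $q={\rm lcm}(q_1,q_2)$ is private and divides at least $m_b$ of them.

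\medskip
\noindent (b) {\it Fewer than $m_{a'}$ weights at $a$ are $\le|a-a'|$.}

A weight greater than $D/2$ equals some $|a-b|$ and occurs at most $m_b$ times. Arrange the weights, and the distances $|a-b|$ with multiplicities $m_b$, in decreasing order. If (b) failed, each weight would be at most the corresponding distance. Then (2.1) would give $\nu_a=0$.

\medskip
By (a) and (b), $s=a_2-a_1$ is not private for $\{a_1,a_2\}$. So some $b\in\{a_3,a_4\}$ is congruent to $a_1$ modulo $s$, and $b'-a_1$ is prime to $s$. Suppose that a prime $p$ divides $s$, and let $j\in\{1,2\}$. Exactly $m_{b'}$ weights at $a_j$ are prime to $p$, so at most $m_{b'}$ are private for $\{a_j,b'\}$. By Lemma 2.3, at most $m_{a_j}$ weights at $b'$ are private for this pair. Every weight at $b'$ which is private for neither of these two pairs divides $b-b'$. There are at least $m_b$ such weights, contrary to (b).

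Hence $s=1$. By symmetry we may write $A=\{0,1,R,R+1\}$ with $R\ge4$.

Now every weight greater than 1 is private for a long pair. For a long pair $\{a,b\}$ of length $d$ apply Lemma 2.3. Take for $q$ the largest power of 2 dividing $d$ if $d$ is even, and any prime divisor of $d$ otherwise. Then the quotients $d/w$ for the weights $w$ divisible by $q$ are odd, so at least $m_b-1$ weights at $a$ equal $d$. By Lemma 2.2(i) there are two possibilities. Either all private weights equal $d$, or the pair is {\it split}: $m_a=m_b$, and one copy of $d$ is replaced by two or more pairwise coprime numbers greater than 1 with product $d$. These factors are the same at $a$ and at $b$. Each split pair at $a$ lowers by at least one the number of weights equal to 1, which would otherwise be $m_{a'}$.

Suppose that $\{0,R+1\}$ is split. If $R$ is not a weight at $0$, then $\{0,R\}$ is split as well, $m_0=m_R=m_{R+1}=1$, and $m_1\ge2$. Then no pair containing 1 is split, and $\nu_1=0$, a contradiction.

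So $R$ is a weight at $0$, and $F_0$, $F_R$ lie in one component of $X^{\Z/R}$. The weights at $0$ and at $R$ therefore agree modulo $R$ up to sign. Discard the weights private for $\{0,R\}$ and those congruent to $\pm1$. What remains is a bijection between the factors $w$ of $R+1$ and the factors $w'$ in a splitting of $R-1$, with $w\equiv\pm w'\pmod R$. This forces $w=w'=2$, or $w=(R+1)/2$ and $w'=(R-1)/2$. So the two splittings are $2\cdot\frac{R\pm1}2$. In one of them the factors are not coprime, again a contradiction.

Thus the only split pair at $0$ has length $R$, and the same holds at $R+1$. This gives $\delta_0<R$ and $\delta_{R+1}<R$.
\end{proof}

\section{The index polynomial}

From now on $T$ has rank two and acts effectively. By (2.1) every weight at $a$ is parallel to some $a-b$. Hence $A\subset\Z^2$ is not collinear.

By a {\it line} we mean an affine line $\ell\subset\R^2$ containing at least two points of $A$. Consider the circle in $T$ annihilated by the direction of $\ell$. One component $X_\ell$ of its fixed set contains precisely the $F_a$ with $a\in\ell$. This is a cohomology projective space with an action of the quotient circle, so Section 2 applies to it.

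\subsection{Twisted Dirac operators}

We regard weights as linear functions of $\xi\in{\rm Lie}\,T=\R^2$, and $x$ as a third real variable. The coefficient of $x$ in a linear form $r(x,\xi)$ is its {\it slope}.

By Wu's formula $w_2(X)=(n+1)x$. So for $j\in\frac{n+1}2+\Z$ there is a ${\rm Spin}^c$ structure with class $2jx$. The Atiyah--Singer theorem shows that
$$
\chi_j=\int_Xe^{jx}\hat A^T(X)
$$
is a finite sum of exponentials $e^\alpha$, $\alpha\in\frac12\Z^2$, with integer coefficients (see \cite{Pe1,Ha}). If $n$ is odd, then $\chi_0=0$ by \cite{AH}. The localization formula reads
$$
\chi_j=\sum_aP_a(j)e^{ja},\qquad
P_a(j)=\pm\int_{F_a}\frac{e^{jy}\hat A(F_a)}{\prod_i\sh(w_i+y_i)}. \eqno (3.1)
$$
Here $P_a$ is a polynomial in $j$ of degree less than $m_a$. Put
$$
G=\sum_{j>0}\chi_je^{-jx}=\sum_aG_a,\qquad
G_a=\sum_{j>0}P_a(j)e^{-j(x-a)},
$$
$$
\Psi=G\prod_{b\in A}\sh(x-b)^{m_b}.
$$
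Each $G_a$ is a rational function of exponentials. Its expansion for $x\to-\infty$ is $-\sum_{j\le0}P_a(j)e^{-j(x-a)}$.

\begin{prop}
$\Psi$ is a finite sum $\sum c_re^r$ in which the coefficients $c_r$ and the slopes of the forms $r$ are integers. It is an even function of $(x,\xi)$. The substitution $x=a+y$, $y^{m_a}=0$, turns $\Psi$ into $\mathcal B(X)|_{F_a}$.
\end{prop}

\begin{proof}
By (3.1) the sequence $\chi_j$ satisfies the linear recurrence with characteristic polynomial $\prod(z-e^a)^{m_a}$. This gives the first assertion. Since $\chi_j(-\xi)=(-1)^n\chi_{-j}(\xi)$ and the term with $j=0$ is absent, we have $G(-x,-\xi)=(-1)^{n+1}G(x,\xi)$. Hence $\Psi$ is even.

The polar part of $G_a$ at $y=x-a=0$ is $\int_0^\infty P_a(j)e^{-jy}dj$. So the residue of $e^{jx}G$ at $x=a$ is $P_a(j)e^{ja}$. By (2.1), this is also the residue of $e^{jx}\hat A^T(X)/\prod_b(x-b)^{m_b}$. As this holds for all $j$, the two polar parts coincide, which is the last assertion.
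\end{proof}

\subsection{The Newton polytope}

Let $\Delta$ be the convex hull of the exponents of $\Psi$. For $\eta=(x,\xi)$ put $N(\eta)=\max_{r\in\Delta}r(\eta)$. Let $\Delta_\eta$ be the face on which the maximum is attained, and let $\Psi_\eta$ be the sum of the terms of $\Psi$ on this face.

Let $S$ be the sphere of rays in $\R^3$. The points $(\pm1,0)$ are its {\it poles}. The equation $x=a(\xi)$ defines a great circle $C_a$, which misses the poles. These circles divide $S$ into closed convex polygons, the {\it chambers}. The points where circles meet are the {\it nodes}. Each line $\ell$ corresponds to a pair of antipodal nodes, and the circles through them are the $C_a$ with $a\in\ell$.

For $\eta\in C_a$ put
$$
\omega(\eta)=\frac12\sum_i|w_i(\xi)|,
$$
where the $w_i$ are the weights at $a$. This is positive because the action is effective. At a node it does not depend on the choice of $a$, because $X_\ell$ is connected.

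\begin{theorem}
On every circle $C_a$ we have
$$
N(\eta)=\frac12\sum_bm_b|x-b(\xi)|-\omega(\eta). \eqno (3.2)
$$
Equivalently, the substitution $x=a$ maps $\Delta$ onto the Newton polygon of $\psi_a$.
\end{theorem}

\begin{proof}
By (2.2), the right side of (3.2) is the support function of the Newton polygon of $\psi_a=\Psi|_{x=a}$. So it is at most $N$. We prove the opposite inequality.

For $\eta$ off the circles, expand each $1/\sh(x-b)$ as a geometric series in the exponentials which decay along $\eta$. This gives an expansion $G^\eta$ of $G$ that depends only on the chamber. Fix a linear form $r$, and let $\rho(\eta)$ be the coefficient of $e^r$ in $G^\eta$.

For generic $\eta$ we may compute $G^\eta$ by expanding each $G_a$ separately, together with the denominators in (3.1). When $\eta$ crosses $C_a$ at a generic point $\eta_0$, only the expansion of $G_a$ changes. The change is
$$
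\pm\sum_jP_a(j)e^{-j(x-a)},
$$
with $P_a(j)$ expanded along $\eta_0$. By (3.1), every exponent here takes a value $\le-\omega(\eta_0)$ at $\eta_0$. Hence $\rho$ is constant on each component of $S\setminus K$, where $K$ is the closed set
$$
K=\Big\{\eta\in\bigcup_aC_a:\ r(\eta)+\omega(\eta)\le0\Big\}.
$$

The connected set $\{r\ge0\}$ misses $K$ and contains a pole. Near the two poles the expansions are $\sum_{j>0}\chi_je^{-jx}$ and $-\sum_{j<0}\chi_je^{-jx}$. In each of them all exponents are negative at the pole in question. So $\rho=0$ on the component of $S\setminus K$ which contains $\{r\ge0\}$.

The function $r+\omega$ is convex on the plane $x=a$. Hence $K\cap C_a$ is empty or an arc, and $C_a\setminus K$ is connected and meets $\{r\ge0\}$. Thus $\rho=0$ near every point of $C_a\setminus K$.

Since $r$ was arbitrary, we have proved the following. If $\eta_0\in C_a$ and $\eta$ is near $\eta_0$, then every exponent of $G^\eta$ is at most $-\omega(\eta_0)$ at $\eta_0$. It remains to multiply by $\prod\sh(x-b)^{m_b}$.
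\end{proof}

\begin{cor}
If $\eta\in C_a$ is not a node, then $\Delta_\eta$ is a point or a segment parallel to $x-a$.
\end{cor}

\begin{proof}
Near $\eta$ the function (3.2) is linear on the plane $x=a$.
\end{proof}

\subsection{The faces at the nodes}

Let $\eta$ be a node and $\ell$ its line. Choose $o\in A\cap\ell$ and a primitive vector $u$ along $\ell$, and identify $o+tu$ with $t\in\R$. Write $A\cap\ell=\{a_1<\dots<a_k\}$. In this subsection $D$, $\nu_a$ and $\delta_a$ refer to $X_\ell$.

A linear form vanishing at $\eta$ can be written as $s(x-o)+cu$. We regard it as the affine function $v(t)=st+c$. The substitution $x=a$, $a\in\ell$, sends it to $v(a)u$.

\begin{lemma}
There is a linear form $\lambda$ such that $\Phi=e^{-\lambda}\Psi_\eta$ has the following properties. Its exponents vanish at $\eta$ and have integer slopes. It is even, and it restricts to $\pm\mathcal B(X_\ell)$ on each $F_a\subset X_\ell$. Its Newton polygon $\Pi$ satisfies
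$$
\{v(a):v\in\Pi\}=[-\delta_a/2,\ \delta_a/2],\qquad a\in A\cap\ell. \eqno (3.3)
$$
\end{lemma}

\begin{proof}
Give the normal bundle $\mathcal N$ of $X_\ell$ the complex structure whose weights are positive at $\eta$. The class $c_1^T(\mathcal N)$ is a linear form in $(x,\xi)$ with integer slope. Put
$$
2\lambda=\sum_{b\notin\ell}\pm m_b(x-b)-c_1^T(\mathcal N),
$$
where the signs make the terms of the sum positive at $\eta$. By (3.2), $\lambda(\eta)=N(\eta)$. So $\Psi_\eta$ restricts on $F_a$ to the part of (2.2) of highest degree along $\eta$. The factors of (2.2) not parallel to $\ell$ contribute $\pm e^\lambda$ to this part, and the others give $\pm\mathcal B(X_\ell)$. Formula (3.3) follows from Theorem 3.1.

Let $M=\sum_{a\in\ell}m_a$. The definition of $\delta_a$ gives $\delta_{a_1}+\delta_{a_k}<MD$. By (3.3), the slope $s$ of any exponent of $\Phi$ satisfies
$$
|s|\le\frac{\delta_{a_1}+\delta_{a_k}}{2D}<\frac M2. \eqno (3.4)
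$$
These slopes lie all in $\Z$ or all in $\frac12+\Z$. Up to an exponential factor, $\Phi(x,\xi)-\Phi(-x,-\xi)$ is therefore a polynomial in $e^x$ of degree less than $M$. It vanishes to order $m_a$ at $x=a$ for $a\in A\cap\ell$, because $\mathcal B(X_\ell)$ is even. Hence it is zero.

Finally, $\Phi$ is even, has integer coefficients, and $\Phi(0)=\pm1$. So its constant term is odd. Thus $0$ is an exponent and all slopes are integers.
\end{proof}

\begin{defn}
A face of $\Delta$ or $\Pi$ is horizontal if all its points have the same slope. A node $\eta$ is singular if $\Delta_\eta$ is not horizontal. A center of $\eta$ is the zero of $v-v'$, where $v,v'$ are the ends of a non-horizontal edge of $\Pi$.
\end{defn}

Here $\Pi$ may itself be a segment. Since $\Psi$ is even, the antipode of a singular node is singular.

\begin{prop}
At a singular node $k\ge5$, and at least one of the following holds.

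{\rm (I)} The closed interval $[c^-,c^+]$ between the extreme centers contains at least two of the points $a_i$.

{\rm (II)} $\Pi$ has a horizontal edge, and some center lies in $[a_2,a_{k-1}]$.
\end{prop}

\begin{proof}
For all $t<c^-$ the maximum of $v(t)$ on $\Pi$ is attained at the same vertex $v_0$. This vertex has the least slope, which is negative. If $v$ is an exponent of $\Phi$ with a different slope, then $v_0-v$ has slope at most $-1$ and is nonnegative at $c^-$. So $(v_0-v)(t)\ge c^--t$ for $t<c^-$. On the other hand,
$$
\Phi|_{x=a}=\pm e^{\delta_au/2}\prod_w(1-e^{-wu})^{\nu_a(w)}.
$$
Comparing the two expressions, we obtain:

\medskip
\noindent $(*)$ For fixed $w$, the number $\nu_a(w)$ is the same for all $a\in A\cap\ell$ with $a<c^--w$. It is zero if $\Pi$ has no horizontal edge.
\medskip

Suppose first that $\Pi$ has no horizontal edge. If $c^->a_1$, then $\delta_{a_1}>0$ by (3.3). By Lemma 2.2(ii) and $(*)$, some $a_i$ satisfies $c^-\le a_i<a_1+D/4$. If $c^-\le a_1$, then $a_1$ is such a point. Similarly some $a_j$ satisfies $a_k-D/4<a_j\le c^+$. So (I) holds, and $c^-<c^+$.

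It follows that $\Pi$ is two-dimensional in every case. By (3.3) all $\nu_a$ are nonzero, and hence $k\ge4$. If $k=4$, then Proposition 2.1 and (3.4) give $|s|<1$, so all slopes are zero. Therefore $k\ge5$.

Now suppose that $\Pi$ has a horizontal edge. We claim that $c^-\le a_{k-1}$. Assume the contrary. By $(*)$, $\nu_{a_1}(w)=\nu_{a_2}(w)$ for $w\le a_{k-1}-a_2$. By Lemma 2.2(ii), $a_{k-1}-a_2>D/2$. So for larger $w$ both functions are nonnegative, and $\nu_{a_2}(w)$ can be nonzero only at $w_0=a_k-a_2$.

Thus $\nu_{a_1}-\nu_{a_2}$ is nonnegative away from $w_0$. Its total sum is zero, and so is its sum over the multiples of any prime power. Hence every $w$ in its support has the same prime power divisors as $w_0$. This gives $\nu_{a_1}=\nu_{a_2}$. But $\delta_{a_1}=2v_0(a_1)>2v_0(a_2)=\delta_{a_2}$, which proves the claim.

By symmetry $c^+\ge a_2$. So either (II) holds, or $c^-<a_2<a_{k-1}<c^+$ and (I) holds.
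\end{proof}

\begin{lemma}
If $A$ lies on two lines, then there are no singular nodes.
\end{lemma}

\begin{proof}
Let $A\subset\ell\cup\ell'$. Any other line contains only two points of $A$, so the weights along it are those of the linear model.

If $\ell$ and $\ell'$ are parallel to $u$, then every $\psi_a$ is a function of $u$. So $N$ vanishes at the four nodes of $\ell$ and $\ell'$. By convexity it vanishes on the plane $u=0$, and $\Delta$ is horizontal.

Let $\ell\cap\ell'=\{c\}$. For $a\ne c$ we can write $\psi_a=\varphi_a(a-c)$, where $\varphi_a$ is a function of one variable. By Proposition 3.1, $\psi_a=\psi_b$ where $a(\xi)=b(\xi)$. Applying this to points on different lines, we see that all $\varphi_a$ are equal.

Suppose that $\varphi_a\ne1$. Apply Lemma 2.2(ii) to a point of $A\cap\ell$ farthest from $c$. It gives a rational $s$, $0<s<1/2$, with the following property: for every $a\in A\cap\ell$, $a\neq c$, one of the points $c+(1\pm s)(a-c)$ lies in $A$. Since $A$ is finite, $(1+s)^i(1-s)^j=1$ for some $i,j\ge0$, not both zero. This is impossible, as a prime in the denominator of $s$ shows.

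So $\psi_a=1$ for $a\ne c$. But the proof of Proposition 3.2 shows that $\nu_a\ne0$ at all points of the line of a singular node.
\end{proof}

\section{There are no singular nodes}

We use geographical terms on $S$. The north pole is $(1,0)$, the longitude $\theta$ is the argument of $\xi$, and east is the direction of increasing $\theta$. The two chambers containing the poles are {\it polar}. Since $A$ is not collinear, they are disjoint, and no chamber contains antipodal points. On a non-polar chamber $\theta$ varies by less than $\pi$.

For an edge $E$ of $\Delta$, its {\it crease} is the set $\{\eta:\Delta_\eta\supset E\}$. This is an arc of a great circle, or the whole circle. At an end of a crease the face $\Delta_\eta$ is two-dimensional.

At a singular node choose the sign of $u$ so that $u$ increases eastwards. A direction which is not along the meridian lies on a circle $x-o=tu$, and we call $t$ its {\it label}. The circles $C_a$ give $2k$ {\it rays} from the node, one eastern and one western for each label $a_i$. Since $\Pi=-\Pi$, each center is the label of an eastern and of a western crease. If $\Pi$ has a horizontal edge, then creases also leave the node due north and due south.

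\begin{lemma}
Let $\Delta_\eta$ be non-horizontal.

{\rm (i)} If $\eta$ is interior to a side of a chamber, then both ends of this side are singular.

{\rm (ii)} If $\eta$ is interior to a non-polar chamber, then this chamber has a singular node strictly east of $\eta$ and one strictly west of $\eta$.
\end{lemma}

\begin{proof}
(i) By Corollary 3.1, $\Delta_\eta$ is an edge whose crease runs along the side and cannot end inside it.

(ii) Choose a non-integer $\sigma$ between the extreme slopes of $\Delta_\eta$. For each $\xi$ the convex function $x\mapsto N(x,\xi)-\sigma x$ has a unique minimum point $\gamma(\xi)$. The graph of $\gamma$ is a closed curve through $\eta$ which meets each meridian once. It consists of creases of non-horizontal edges.

Follow it east or west until it first meets a circle $C_a$. It arrives along a crease not contained in $C_a$. By Corollary 3.1 the meeting point is a node, and this node is singular.
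\end{proof}

Assume that singular nodes exist. We take them as the vertices of a graph $\Gamma\subset S$, whose edges we call {\it links}.

In a non-polar chamber the links are the sides of the convex hull of its singular nodes. There is one link if the chamber has two such nodes, and none if it has fewer. In a polar chamber we join each singular node to the next one eastwards, by a curve along which $\theta$ increases. This curve is the side of the chamber if no other node of the chamber is passed. Otherwise it runs through the interior, and it may be a loop.

Links meet only at vertices, and no $C_a$ crosses a link at an interior point. Lemma 4.1 gives the following property.

\medskip
\noindent $(**)$ Let $c$ be a center of a vertex. Then an eastern and a western link leave this vertex, with labels as follows. If $c=a_i$, both labels equal $c$. If $a_i<c<a_{i+1}$, both lie in $[a_i,a_{i+1}]$. Here $a_0=-\infty$ and $a_{k+1}=\infty$.
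\medskip

The components of $S\setminus\Gamma$ are called {\it regions}. Two consecutive links at a vertex $v$ bound an {\it angle} of a region $F$.

\begin{defn}
The angle is special if a meridian segment $vv^*$ leaves $v$ inside it and has the following properties. The open segment lies in $F$ and in the interior of one chamber, and $v^*$ is a node in $F$ lying on at least four circles.

A special angle has size 1. Any other angle has size $f(i)$, where $i$ is the number of rays strictly inside it and
$$
f(0)=\tfrac13,\qquad f(1)=\tfrac12,\qquad f(2)=\tfrac35,\qquad f(i)=\tfrac23\ \mbox{ for } i\ge3.
$$
\end{defn}

\begin{lemma}
At every vertex $v$ the sum of the sizes is at least 2.
\end{lemma}

\begin{proof}
A sector between any two links, with $i$ rays strictly inside, contributes at least $f(i)$. Indeed, if further links subdivide it, it contributes at least $2/3$. Consider the two cases of Proposition 3.2.

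\medskip
\noindent (I) Let $a_p,\dots,a_q$, $p<q$, be the points in $[c^-,c^+]$. By $(**)$ there are eastern links with labels $e^\pm$ and western links with labels $w^\pm$, where
$$
e^-,w^-\in[a_{p-1},a_p],\qquad e^+,w^+\in[a_q,a_{q+1}].
$$
They bound four sectors. Let $\alpha,\alpha'$ count the $a_i$ greater than $e^+,w^+$, respectively. Let $\beta,\beta'$ count those less than $e^-,w^-$. Then $|\alpha-\alpha'|\le1$ and $|\beta-\beta'|\le1$. The northern and southern sectors contain $\alpha+\beta'$ and $\alpha'+\beta$ rays. The eastern and western sectors contain at least $k-2-\alpha-\beta$ and $k-2-\alpha'-\beta'$ rays.

If each sector contains a ray, the sum is at least $4f(1)=2$. Otherwise we claim that, for some $\varepsilon,\varepsilon'\in\{0,1\}$, the other three sectors contain at least $3-\varepsilon$, $3-\varepsilon'$ and $\varepsilon+\varepsilon'$ rays.

If the northern sector is empty, take $\varepsilon=\alpha'$ and $\varepsilon'=\beta$, and use $k\ge5$. If the eastern sector is empty, then $q=p+1$, $e^-=a_p$, $e^+=a_q$ and $\alpha+\beta=k-2$. Take $\varepsilon=\alpha-\alpha'$ and $\varepsilon'=\beta-\beta'$. The remaining two cases are symmetric. Finally,
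$$
f(0)+f(3-\varepsilon)+f(3-\varepsilon')+f(\varepsilon+\varepsilon')\in\left\{2,\ \tfrac{21}{10},\ \tfrac{32}{15}\right\}.
$$

\medskip
\noindent (II) By $(**)$ there are an eastern and a western link with labels in $[a_2,a_{k-1}]$. By symmetry it suffices to show that the northern sector between them contributes at least 1.

Let $C$ be the chamber due north of $v$. At $v$ it is bounded by the eastern ray $a_k$ and the western ray $a_1$. Both rays lie strictly inside our sector. If links leave $v$ in two directions within $C$, then the sector contains three angles, and we are done.

Otherwise $C$ is non-polar and has at most one singular node besides $v$. Follow the crease which leaves $v$ due north. A two-dimensional face can be horizontal only at a pole. So by Lemma 4.1(ii) this crease does not end in the interior of $C$. By Corollary 3.1 it reaches the boundary of $C$ at a node $v^*$.

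If $v^*$ is singular, then $vv^*$ is a link. It divides the sector into two parts, each containing a ray, and these contribute at least $2f(1)=1$. If $v^*$ is not singular, then its face is a horizontal segment. By (3.3) all $\nu_a$ on its line are nonzero, so at least four circles pass through $v^*$. The segment $vv^*$ meets $\Gamma$ only at $v$. Thus the sector contains a special angle.
\end{proof}

\begin{lemma}
Let a region $F$ be a disc with $l$ angles which contains no pole. Then the sum of the sizes of its angles is at most $l-2$.
\end{lemma}

\begin{proof}
The longitude has a continuous real branch on $F$, and this assigns a value of $\theta$ to each angle.

Suppose that $F$ has special angles. Take one with the least $\theta$, and follow four circles westwards from its node $v^*$. None of them stays in $F$, since each goes around the poles. So they first meet $\Gamma$ at vertices. These vertices are distinct, because the circles meet only at $\pm v^*$, which are not singular. We have found four angles of $F$ with smaller $\theta$, and they are not special. A special angle with the greatest $\theta$ gives four more. Hence the sum is at most $l-8/3$.

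Suppose that $F$ has no special angle. If $l\ge6$, the sum is at most $2l/3\le l-2$. Let $l\le5$. By $(**)$ there is no vertex of degree one, and by construction a cycle of one or two links goes around the poles. So $l\ge3$.

The boundary of $F$ contains no antipodal vertices $\pm v$. Indeed, they would be joined by two links through some vertex $v'$. No circle would separate $v'$ from $v$ or from $-v$, so every circle would pass through $v$ or $v'$. This is excluded by Lemma 3.2.

Now take an angle with $i$ rays inside, and follow each ray to the first vertex on it. By the last paragraph these arcs are shorter than $\pi$, so their ends are distinct. They also differ from the other ends of the two links bounding the angle. Indeed, such an arc joining two singular nodes of one chamber is a side of that chamber, and hence a link. Therefore $l\ge i+3$, and $f(i)=1-2/(i+3)\le1-2/l$.
\end{proof}

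\begin{theorem}
There are no singular nodes.
\end{theorem}

\begin{proof}
Assume the contrary, and let $\Gamma$ have $V$ vertices and $E$ links. Euler's formula reads $V-E+\sum_F\chi(F)=2$. Here $\chi(F)=1$ for a disc and $\chi(F)\le0$ otherwise. Let $l_F$ be the number of angles of $F$ and $\sigma_F$ the sum of their sizes. Then $\sum l_F=2E$, and $\sum\sigma_F\ge2V$ by Lemma 4.2. Hence
$$
\sum_F\big(\sigma_F-l_F+2\chi(F)\big)\ge4.
$$
We always have $\sigma_F\le l_F$. So by Lemma 4.3 a term can be positive only for a disc containing a pole, and it is then at most 2. Consequently the poles lie in two different discs, and all angles of these discs are special.

Let $F$ be the northern disc. The polar chambers have no singular nodes: otherwise the region around a pole would lie in the interior of one chamber and have no special angles. So all links are arcs of great circles.

By $(**)$, a special angle is bounded by an eastern and a western link. Hence $\theta$ is monotone along the boundary of $F$, which goes once around the poles. Let $v_i=(g_i,\xi_i)$ be its vertices in cyclic order, and let $v_i^*=(h_i,\xi_i)$. Extend the values $g_i$ and $h_i$ to functions $g$ and $h$ on $\R^2$ which are linear on each cone spanned by $\xi_i,\xi_{i+1}$. Then $F=\{x>g(\xi)\}$, and $h>g$ away from $0$.

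Let $C_a$ pass through $v_i^*$. It crosses no link and misses the open segments $v_{i\pm1}v^*_{i\pm1}$. So for each sign either $a(\xi_{i\pm1})=g_{i\pm1}$ or $a(\xi_{i\pm1})\ge h_{i\pm1}$. For each sign the first case occurs for at most one $a$. Since four circles pass through $v_i^*$, one of them satisfies
$$
a(\xi_i)=h_i,\qquad a(\xi_{i-1})\ge h_{i-1},\qquad a(\xi_{i+1})\ge h_{i+1}.
$$
Thus $h$ is concave near each $\xi_i$, and hence concave on $\R^2$.

In the same way the southern disc is $\{x<g'(\xi)\}$, and there is a convex positively homogeneous function $h'<g'$. The two discs are disjoint, so $h'<g'\le g<h$. For $\xi\ne0$ we get
$$
0\le h'(\xi)+h'(-\xi)<h(\xi)+h(-\xi)\le0,
$$
a contradiction.
\end{proof}

\section{The Petrie conjecture for tori of rank two}

\begin{theorem}
Let a two-dimensional torus $T$ act smoothly and effectively on a cohomology $\CP^n$, denoted by $X$. Then $\psi_a=\psi$ does not depend on $a$, and
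$$
\hat A^T(X)=\psi\prod_{b\in A}\left(\frac{x-b}{\sh(x-b)}\right)^{m_b}. \eqno (5.1)
$$
In particular, $p(X)=(1+x^2)^{n+1}$.
\end{theorem}

\begin{proof}
By Theorem 4.1 and Lemma 4.1, the face $\Delta_\eta$ is horizontal unless $\eta$ is interior to a polar chamber. Fix $\xi\ne0$. Then the piecewise linear function $x\mapsto N(x,\xi)$ has no corner on the closed interval $[\min_a a(\xi),\max_a a(\xi)]$. So $\Psi_\eta$ is the same for all $\eta=(a(\xi),\xi)$, $a\in A$, and all its terms have one slope.

Substitute $x=a$ and use Theorem 3.1. It follows that the part of $\psi_a$ of highest degree along $\xi$ does not depend on $a$, up to an exponential factor. Up to sign and such a factor, this part is the product of those factors of $\psi_a$ whose arguments vanish at $\xi$. This product is even, so up to sign it does not depend on $a$. Multiplying over all directions and using $\psi_a(0)=1$, we find that $\psi_a=\psi$ for all $a$.

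Next, let $\ell$ be a line through $a$. The polynomial $\Phi$ of Lemma 3.1 is even and its polygon is horizontal. So $\Phi$ does not involve $x$, and $\mathcal B(X_\ell)|_{F_a}$ does not involve $y$. By (2.2), its leading coefficient as $u\to\infty$ is $\pm\beta_a(y)e^{\kappa y}$ for some number $\kappa$. Thus $\beta_a(y)e^{\kappa y}=1$. Since $\beta_a$ is even, $\beta_a=1$. Now (2.2) gives
$$
\mathcal B(X)|_{F_a}=\pm\prod_{\ell\ni a}\mathcal B(X_\ell)|_{F_a}.
$$
Hence $\mathcal B(X)|_{F_a}$ does not involve $y$, and it equals $\psi$. Restriction to $X^T$ is injective, so (5.1) follows.

Putting $\xi=0$, we get $\hat A(X)=(x/\sh x)^{n+1}$ for the total $\hat A$-class. This class determines the rational Pontryagin classes, and $H^*(X;\Z)$ has no torsion.
\end{proof}

\begin{cor}
If a cohomology $\CP^n$ does not satisfy {\rm (1.1)}, then every compact Lie group acting on it smoothly and effectively has rank at most 1, and hence dimension at most 3.
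\end{cor}

Finally we return to genera. Let $P$ be the linear model of $X$. Theorem 5.1 says that the tangent representations of $P$ and $X$ at corresponding fixed points differ by one and the same virtual representation. Write $\nu(w)$ for the multiplicity of the pair $\pm w$ in it, so that $\psi=\prod(\sh w/w)^{\nu(w)}$.

\begin{theorem}
Under the assumptions of Theorem 5.1, every Hirzebruch genus $h$ of oriented manifolds, with characteristic series $H$, satisfies
$$
h^T(X)=h^T(P)\prod_{\pm w}H(w)^{-\nu(w)}.
$$
If $n$ is even, then $\nu=0$. In this case the weights of $X$ are those of $P$, and a genus is rigid on $X$ if and only if it is rigid on $P$.
\end{theorem}

\begin{proof}
All even coefficients of $\log(\sh z/z)$ of positive degree are nonzero. So (5.1) determines the power sums of the equivariant Pontryagin roots of $X$. Therefore (5.1) remains true with $H(z)$ in place of $z/\sh z$ throughout, including in the factors of $\psi$. The rings $H_T^*(X)$ and $H_T^*(P)$ are identified together with their integrals, and the formula follows.

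Let $n$ be even, and take the $L$-genus, $H(z)=z\coth z$. It is rigid \cite{AH} and equals 1 on both $X$ and $P$. The formula then reads $\psi(2\xi)^2=\psi(4\xi)$. Since $\log\psi$ has no terms of degree less than 2, this forces $\psi=1$, i.e. $\nu=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH}
M. F. Atiyah and F. Hirzebruch, Spin-manifolds and group actions, in Essays on Topology and Related Topics, Springer, 1970, 18--28.

\bibitem{Br}
G. E. Bredon, Introduction to Compact Transformation Groups, Academic Press, 1972.

\bibitem{Dej}
I. J. Dejter, Smooth $S^1$-manifolds in the homotopy type of $\CP^3$, {\it Michigan Math. J.} {\bf 23} (1976), 83--95.

\bibitem{De}
A. Dessai, Homotopy complex projective spaces with Pin(2)-action, {\it Topology Appl.} {\bf 122} (2002), 487--499.

\bibitem{DW}
A. Dessai and B. Wilking, Torus actions on homotopy complex projective spaces, {\it Math. Z.} {\bf 247} (2004), 505--511.

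\bibitem{GLS}
V. Guillemin, E. Lerman, and S. Sternberg, On the Kostant multiplicity formula, {\it J. Geom. Phys.} {\bf 5} (1988), 721--750.

\bibitem{Ha}
A. Hattori, Spin$^c$-structures and $S^1$-actions, {\it Invent. Math.} {\bf 48} (1978), 7--31.

\bibitem{Ja}
D. M. James, Smooth $S^1$ actions on homotopy $\CP^4$'s, {\it Michigan Math. J.} {\bf 32} (1985), 259--266.

\bibitem{Kr}
I. M. Krichever, Formal groups and the Atiyah--Hirzebruch formula, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 38} (1974), 1289--1304.

\bibitem{Ma}
M. Masuda, On smooth $S^1$-actions on cohomology complex projective spaces. The case where the fixed point set consists of four connected components, {\it J. Fac. Sci. Univ. Tokyo Sect. IA Math.} {\bf 28} (1981), 127--167.

\bibitem{Me}
E. Melchior, \"Uber Vielseite der projektiven Ebene, {\it Deutsche Math.} {\bf 5} (1941), 461--475.

\bibitem{Mus1}
O. R. Musin, Actions of a circle on homotopy complex projective spaces, {\it Math. Notes} {\bf 28} (1980), 533--540.

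\bibitem{Mus2}
O. R. Musin, On rigid Hirzebruch genera, arXiv:0809.3063.

\bibitem{Ni}
J. Nienhaus, An improved four-periodicity theorem and a conjecture of Hopf with symmetry, arXiv:2211.13151.

\bibitem{Pe1}
T. Petrie, Smooth $S^1$ actions on homotopy complex projective spaces and related topics, {\it Bull. Amer. Math. Soc.} {\bf 78} (1972), 105--153.

\bibitem{Pe2}
T. Petrie, Torus actions on homotopy complex projective spaces, {\it Invent. Math.} {\bf 20} (1973), 139--146.

\bibitem{Sk}
T. Skjelbred, Combinatorial geometry and actions of compact Lie groups, {\it Pacific J. Math.} {\bf 79} (1978), 197--205.

\bibitem{TW}
E. Tsukada and R. Washiyama, $S^1$-actions on cohomology complex projective spaces with three components of the fixed point sets, {\it Hiroshima Math. J.} {\bf 9} (1979), 41--46.

\bibitem{Wa}
K. Wang, Differentiable circle group actions on homotopy complex projective spaces, {\it Math. Ann.} {\bf 214} (1975), 73--80.

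\end{thebibliography}
\end{document}
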